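\documentclass[12pt]{amsart}

\usepackage{latexsym,amssymb,amsmath,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}

\def\K{K\"ahler }
\def\KE{K\"ahler-Einstein }
\def\KR{K\"ahler-Ricci }
\def\Ric{\text{\rm Ric}}
\def\Rc{\text{\rm Rc}}
\def\Rm{\text{\rm Rm}}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\p{\partial}
\def\heat{(\p_t-\Delta)}
\def\tr{\operatorname{tr}}
\def\e{\epsilon}
\def\Tor{\mathcal{T}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[K\"ahler-Einstein metrics and negative curvature]
{Complete K\"ahler-Einstein metrics on manifolds with negative holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


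\begin{abstract}
We prove that every complete \K manifold with holomorphic sectional curvature bounded above by a negative constant carries a complete negative \KE metric. No lower curvature bound, Stein condition or special exhaustion function is assumed. Every \K metric on such a manifold generates a unique instantaneously complete \KR flow, which exists for all time and converges to the \KE metric after rescaling. We also show that an upper bound on the holomorphic sectional curvature of a complete \K metric suffices for short-time existence, and that instantaneously complete \KR flows are unique on every complex manifold.
\end{abstract}

\maketitle

\section{introduction}

A theorem of Wu and Yau \cite{WuYau2020} says that a complete \K manifold whose holomorphic sectional curvature lies between two negative constants carries a complete negative \KE metric. It is the noncompact counterpart of \cite{WuYau2016,TosattiYang2017}. Proofs by the \KR flow were given by Nomura \cite{Nomura} in the compact case and by Tong \cite{Tong} in the noncompact case. The two-sided bound forces the whole curvature tensor to be bounded, and one would like to know whether the upper bound alone is enough; see for example the introduction of \cite{Lee}. This was known under an extra hypothesis at infinity. Huang, Lee, Tam and Tong \cite{HLTT} proved it when there is an exhaustion function with bounded gradient and complex Hessian. Lee \cite{Lee} proved it when the manifold is Stein, and constructed in that case a long-time \KR flow from an arbitrary \K metric.

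In this paper we answer the question in general. We remove the Stein assumption from \cite[Theorem 1.1]{Lee}, and we show that the flow is unique.

\begin{thm}\label{main}
Let $M^n$ be a complex manifold with a complete \K metric $h$ whose holomorphic sectional curvature satisfies $H_h\le-\kappa$ for some $\kappa>0$. For every \K metric $g_0$ on $M$, complete or not, there is a unique instantaneously complete \KR flow $g(t)$ on $M\times[0,\infty)$ with $g(0)=g_0$. It satisfies
\begin{equation}\label{main-est}
\tr_{g(t)}h\le \frac{2n}{(n+1)\kappa t},
\end{equation}
and $t^{-1}g(t)$ converges in $C^\infty_{loc}$, as $t\to\infty$, to a complete \KE metric which does not depend on $g_0$.
\end{thm}

\begin{cor}\label{main-cor}
If $(M^n,h)$ is a complete \K manifold with $H_h\le-\kappa<0$, then $M$ has a unique complete \K metric $g_{KE}$ with $\Ric(g_{KE})=-g_{KE}$. Moreover $\tr_{g_{KE}}h\le \frac{2n}{(n+1)\kappa}$.
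\end{cor}

Equality holds in the last estimate for complex hyperbolic space. Theorem \ref{main} rests on two results in which negativity plays no role. The first concerns existence. Shi \cite{Shi} constructed the flow from complete metrics of bounded curvature, and Giesen and Topping \cite{GT} from all metrics when $n=1$. In higher dimensions the constructions in \cite{LeeTam,HLTT,HLT,ChauLee} allow unbounded curvature, but use an exhaustion with controlled complex Hessian or a reference metric of bounded curvature. We need neither.

\begin{thm}\label{exist}
Let $(M^n,h)$ be a complete \K manifold with $H_h\le K$ for some $K\ge0$, and let $g_0\ge h$ be a \K metric. Then there is a complete \KR flow $g(t)$ on $M\times[0,\frac1{nK})$ with $g(0)=g_0$ and
$$\tr_{g(t)}h\le\frac{n}{1-nKt}.$$
Here $\frac1{nK}=\infty$ if $K=0$.
\end{thm}

The second concerns uniqueness. For $n=1$ it is Topping's theorem \cite{Topping}. In higher dimensions, Huang and Peng \cite{HP1} recently proved uniqueness of instantaneously complete flows when the initial metric is dominated by a complete metric with Ricci curvature bounded below and satisfies a positivity condition. Their theorem also covers some non-\K initial data; see \cite{HP2} for a Riemannian result. In the \K case no such hypothesis is needed.

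\begin{thm}\label{unique}
On any complex manifold $M$, two instantaneously complete \KR flows on $M\times[0,T]$ with the same initial metric coincide.
\end{thm}

The following examples illustrate the results.

\begin{ex}
Let $X$ be a finite product whose factors are quotients of complex balls by torsion-free discrete groups, or compact \K manifolds with $H<0$. Holomorphic sectional curvature does not increase on passing to a submanifold, so every properly immersed complex submanifold of $X$ has a complete negative \KE metric. The submanifold may contain compact curves, and its second fundamental form may grow arbitrarily fast.
\end{ex}

\begin{ex}
Every complete \K metric with $H\le0$ generates a unique complete \KR flow, and this flow exists for all time. This applies to the induced metric on any closed complex submanifold of $\mathbb C^m$.
\end{ex}

To prove Theorem \ref{exist}, we follow Lee and Tam \cite{LeeTam} (see also Hochard \cite{Hochard}) and run the Chern-Ricci flow from a conformal completion of a bounded domain. Completeness of $h$ makes the torsion of the completion small, but gives no control on the derivative of the torsion. That derivative appears in the Schwarz lemma, which is why the earlier work needs a Hessian bound. We instead integrate the Schwarz inequality against a solution $u$ of the conjugate heat equation and move the derivative onto $u$. The main point is then an $L^1$ bound for $\nabla u$ that depends only on the sup norm of the torsion (Proposition \ref{fisher}). It is a variant, with a smaller exponent, of Perelman's bound for the $\mathcal F$-functional \cite{Perelman}. Theorem \ref{unique} is proved by a maximum principle in which the time variable is doubled, a device familiar from the theory of viscosity solutions.

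\section{a-priori estimates for the \KR flow}

Manifolds are connected, and flows are smooth up to $t=0$. For a Hermitian metric $g$ with form $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ we write
$$R_{i\bar j}=-\p_i\p_{\bar j}\log\det g,\qquad R=g^{i\bar j}R_{i\bar j},\qquad \Delta=g^{i\bar j}\p_i\p_{\bar j},$$
and $\Ric=(R_{i\bar j})$. The Chern-Ricci flow \cite{TW} is
\begin{equation}\label{flow}
\p_t g_{i\bar j}=-R_{i\bar j}.
\end{equation}
It preserves $d\omega$, so it is the \KR flow on any open set where $g(0)$ is K\"ahler. A solution is \emph{complete} if every $g(t)$ is complete, and \emph{instantaneously complete} if this holds for $t>0$. Along \eqref{flow},
\begin{equation}\label{scalar}
\p_t\log\det g=-R,\qquad \heat R=|\Ric|^2\ge R^2/n.
\end{equation}
We normalize the underlying Riemannian metric as $4\,\mathrm{Re}(g_{i\bar j}dz^i\otimes d\bar z^j)$, so that $|\nabla v|^2=g^{i\bar j}v_iv_{\bar j}$ for real $v$. In the \K case, $\Delta$ is then the Laplace-Beltrami operator and \eqref{flow} is Hamilton's Ricci flow.

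The condition $H_h\le K$ means $R^h(X,\bar X,X,\bar X)\le K|X|_h^4$ for all $(1,0)$-vectors $X$. Royden's lemma \cite[p.~552]{Royden} states that if $h$ is \K with $H_h\le K$, $K\in\mathbb R$, and $\lambda_i$ are the eigenvalues of $h$ with respect to a Hermitian metric $g$, then
\begin{equation}\label{royden}
g^{i\bar j}g^{p\bar q}R^h_{i\bar jp\bar q}\le\frac K2\Big[\Big(\sum\lambda_i\Big)^2+\sum\lambda_i^2\Big].
\end{equation}

We first recall the cutoff functions used by Perelman \cite{Perelman} and Chen \cite{Chen}.

\begin{lma}\label{cutoff}
Let $g(t)$ be a complete \KR flow on $M\times[a,b]$, $p\in M$ and $\theta>0$. There is a continuous, compactly supported $\eta:M\times[a,b]\to[0,1]$ with $\eta(p,\cdot)=1$ such that
$$\heat\eta\le\theta,\qquad|\nabla\eta|^2\le\theta$$
wherever $\eta>0$ and $t>a$. This holds in the barrier sense: at each such point the inequalities are satisfied by a smooth function touching $\eta$ from below.
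\end{lma}

\begin{proof}
Choose $r>0$ with $|\Rm|\le r^{-2}$ on $B_t(p,r)$ for all $t\in[a,b]$. By \cite[Lemma 8.3(a)]{Perelman}, $\heat d_t(p,\cdot)\ge-C(n)/r$ outside $B_t(p,r)$ in the barrier sense. Take $\eta=\chi(d_t(p,\cdot)/A)$ with $A$ large, where $\chi$ is smooth and nonincreasing, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The support is compact because $B_{t'}(p,2A)\subset B_t(p,4A)\Subset M$ for $t'$ near $t$.
\end{proof}

In the maximum principle arguments below we replace $\eta$ by its barrier at the maximum point without comment. The next lemma is \cite[Lemmas 2.1 and 2.2]{Lee}; see also \cite{Chen,HLTT}.

\begin{lma}\label{instant}
An instantaneously complete \KR flow on $M\times[0,T]$ satisfies $R\ge-n/t$. If $M$ has a \K metric $h$ with $H_h\le-\kappa<0$, then it also satisfies \eqref{main-est}.
\end{lma}

\begin{proof}
Suppose $\heat Q\le-\alpha Q^2$ with $\alpha>0$. Take $\eta$ from Lemma \ref{cutoff} on $[a,T]$, where $a>0$. At a positive maximum of $(t-a)\eta^2Q$ we have $\eta\nabla Q=-2Q\nabla\eta$, and hence
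$$0\le\eta^2Q+(t-a)(-\alpha\eta^2Q^2+8\theta Q).$$
So $\alpha(t-a)\eta^2Q\le1+8\theta T$ everywhere. Letting $\theta,a\to0$ gives $Q\le1/(\alpha t)$ at the arbitrary point $p$. By \eqref{scalar} this applies to $Q=-R$ with $\alpha=1/n$. The parabolic Schwarz lemma and \eqref{royden} give
\begin{equation}\label{schwarz}
\heat\log\tr_gh\le-\frac{(n+1)\kappa}{2n}\tr_gh,
\end{equation}
so it also applies to $Q=\tr_gh$ with $\alpha=\frac{(n+1)\kappa}{2n}$.
\end{proof}

The remaining two lemmas are local. Let $B_r\subset\mathbb C^n$ be the ball of radius $r$ about the origin, and let $g_E=(\delta_{ij})$.

\begin{lma}\label{local}
Let $g(t)$ solve \eqref{flow} on $\overline{B_1}\times[0,T]$ with $g(t)\ge\lambda^{-1}g_E$. Then the $C^m$ norm of $g$ on $B_{1/2}\times[0,T]$ is bounded in terms of $n,m,\lambda$, an upper bound for $T$, and bounds for $g(0)$ and finitely many of its derivatives.
\end{lma}

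\begin{proof}
Let $\xi\in C_c^\infty(B_1)$ be a cutoff equal to $1$ on $B_{3/4}$. Then $|\nabla\xi|^2+|\Delta\xi|\le C$. The maximum principle for $-\xi^2R$ and \eqref{scalar} give $R\ge-C$ on $B_{3/4}\times[0,T]$. Thus $\det g\le C$, and hence $g\le Cg_E$ there. By \cite[Theorem 1.1]{SW2}, a solution of \eqref{flow} which is uniformly equivalent to $g(0)$ on a ball has bounded first derivatives and Chern curvature on smaller balls, up to $t=0$. So $g$ is uniformly Lipschitz in space and time. The higher estimates follow from Schauder theory for $\phi=\int_0^t\log\det g\,ds$, which solves $\dot\phi=\log\det(g(0)+\p\bar\p\phi)$ with $\phi(0)=0$.
\end{proof}

The next lemma takes the place of the pseudolocality theorem used in \cite{Lee}, which is not available for our flows.

\begin{lma}\label{initial}
Let $g(t)$ be a \KR flow on $\overline{B_1}\times[0,1]$ and $h$ a \K metric on $\overline{B_1}$ with $H_h\le0$. Suppose that $h$ and $g(0)$ lie between $\lambda^{-1}g_E$ and $\lambda g_E$, and that $\tr_{g(t)}h\le\lambda/t$. Then $\tr_{g(t)}h\le C(n,\lambda)$ on $B_{1/4}\times[0,1]$.
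\end{lma}

\begin{proof}
Put $S=\tr_gh$, $\ell=1+|\log t|$ and $\phi=\int_0^t\log\det g\,ds$, so that $g=g(0)+\p\bar\p\phi$. Since $g\ge\lambda^{-2}tg_E$, we have $\dot\phi\ge-C\ell$ and $\phi\ge-Ct\ell$.

For an upper bound let $\rho=-\log(1-|z|^2)$. Then $\p\bar\p\rho\ge g_E$ and $\det(\rho_{i\bar j})=e^{(n+1)\rho}$. At a positive maximum of $\phi-t((n+1)\rho+A)$ we would have $g\le(\lambda+n+1)\p\bar\p\rho$, and so
$$(n+1)\rho+A\le\dot\phi\le(n+1)\rho+n\log(\lambda+n+1).$$
This is impossible for $A$ large. Hence $\phi\le Ct$ on $\overline{B_{1/2}}\times[0,1]$.

By \eqref{schwarz} with $\kappa=0$, the function $v=S^{1/2}$ satisfies $\heat v\le-|\nabla v|^2/v$. Let $\xi\in C_c^\infty(B_{1/2})$ be a cutoff equal to $1$ on $B_{1/4}$. Then
\begin{align*}
\heat(\xi^2v)&\le v\big(4|\nabla\xi|^2+|\Delta\xi^2|\big)\le C_1t^{-1/2}S,\\
\heat\phi&=\dot\phi-n+\tr_gg(0)\ge\lambda^{-2}S-C\ell .
\end{align*}
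Therefore $Q=\xi^2v-\lambda^2C_1t^{-1/2}\phi$ satisfies
$$\heat Q\le Ct^{-1/2}\ell+\tfrac12\lambda^2C_1t^{-3/2}\phi\le Ct^{-1/2}\ell$$
on $B_{1/2}\times(0,1]$. The function $Q$ is continuous up to $t=0$ and is at most $C$ on the parabolic boundary. Since $t^{-1/2}\ell$ is integrable, $Q\le C$. Using $\phi\le Ct$ once more, we get $\xi^2v\le C$.
\end{proof}

\section{approximation using conformal completion}\label{approx}

In this section we prove Theorem \ref{exist}. Let $h$, $K$ and $g_0$ be as in that theorem. Let $\psi\in C_c^\infty(M)$ satisfy $0\le\psi\le1$ and $|\nabla\psi|_h\le\e\le1$, and let $N$ be a component of $\{\psi>0\}$. On $N$ define
$$F=-\log\psi,\qquad \tilde h=e^{2F}h,\qquad \tilde g_0=\tilde h+(g_0-h).$$
Then $F\ge0$ is an exhaustion function of $N$, and
\begin{equation}\label{data}
\tilde g_0\ge\tilde h,\qquad|\nabla F|_{\tilde h}\le\e,\qquad d\omega_{\tilde g_0}=2\,dF\wedge\omega_{\tilde h}.
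\end{equation}

Cover the support of $\psi$ by finitely many holomorphic charts. Since $\psi$ is Lipschitz, there is $r>0$ such that for every $x\in N$ the map $\zeta\mapsto z(x)+r\psi(x)\zeta$, $|\zeta|\le1$, is defined in one of these charts, and $\frac12\le\psi/\psi(x)\le2$ on its image. Call a tensor on $N$, possibly depending on $t$, \emph{regular} if in the coordinates $\zeta$ its components and their derivatives of each order are bounded independently of $x$. The function $\psi/\psi(x)$ has bounded derivatives in $\zeta$. So $\tilde h$, $\tilde g_0$ and $dF$ are regular, and both metrics are uniformly equivalent to $g_E$ in these coordinates. In other words, they are complete and have bounded geometry of infinite order. These bounds depend on $\psi$ and will only be used qualitatively.

A Hermitian metric with bounded geometry of infinite order is the initial value of a short-time solution of \eqref{flow} which stays uniformly equivalent to it; see \cite{LeeTam} and \cite[Lemma 2.1]{HLTT}. By a \emph{regular solution} we mean a solution which is regular and uniformly equivalent to $\tilde h$. Lemma \ref{local} in the coordinates $\zeta$ shows that there is a regular solution $g(t)$ with $g(0)=\tilde g_0$ for a short time, and that it can be continued as long as $\tr_{g(t)}\tilde h$ stays bounded.

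Fix such a solution on $N\times[0,t_0]$. Because $\Delta F$ is bounded, the maximum principle holds for bounded functions. By \eqref{scalar}, $\heat(tR+n)\ge\frac Rn(tR+n)$, so
\begin{equation}\label{R-low}
R\ge-n/t .
\end{equation}

Let $\nabla$, $\Tor$ and $R_{i\bar jp\bar q}$ be the Chern connection of $g(t)$, its torsion and its curvature. Let $D$, $L$ and $\Rc$ be the Levi-Civita connection, the Laplace-Beltrami operator and the Riemannian Ricci tensor. We write $*$ for universal contractions formed with the metric and the complex structure. The tensor $D-\nabla$ is linear in $\Tor$, and the first Bianchi identities read
\begin{equation}\label{bianchi}
R_{i\bar jp\bar q}-R_{p\bar ji\bar q}=-\nabla_{\bar j}\Tor_{ip\bar q},\qquad
R_{i\bar jp\bar q}-R_{i\bar qp\bar j}=-\nabla_{i}\Tor_{\bar j\bar qp}.
\end{equation}
Thus every Ricci-type trace of the Chern curvature differs from $\Ric$ by contractions of $\nabla\Tor$. It follows that for functions $v$ and real vectors $X$,
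\begin{equation}\label{compare}
Lv=\Delta v+\Tor*\nabla v,\qquad \Rc(X,X)=(\Ric+\nabla\Tor+\Tor*\Tor)*X*X.
\end{equation}

Let $w_0$ be a smooth positive function on $N$ which is constant outside a compact set. We solve the conjugate heat equation
$$-\p_tu=Lu-Ru\quad\text{on }N\times[0,t_0],\qquad u(t_0)=\psi^{2n+1}w_0$$
by writing $u=\psi^{2n+1}w$. The backward equation for $w$ is linear and uniformly parabolic with regular coefficients. By the maximum principle and Schauder estimates, it has a regular solution lying between two positive constants. Put
$$f=\log u,\qquad d\nu_t=u\,dV_{g(t)}.$$
Then $df$ and $\p_tf$ are regular. Also $\nu_t$ is finite, since $dV_{g(t)}\le C\psi^{-2n}dV_h$. As $g(t)$ is complete, regular tensors can be integrated by parts against $\nu_t$. In particular, for regular functions $v$,
\begin{equation}\label{ddt}
\frac d{dt}\int v\,d\nu=\int(\p_t-L)v\,d\nu=\int\big(\p_tv+Lv+2\la\nabla f,\nabla v\ra\big)d\nu ,
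\end{equation}
and for regular tensors $E$,
\begin{equation}\label{ibp}
\Big|\int\nabla\Tor*E\,d\nu\Big|\le C(n)\int|\Tor|\big(|DE|+|E||\nabla f|+|\Tor||E|\big)d\nu .
\end{equation}
The same inequality holds with $\nabla E$ in place of $DE$. By \eqref{ddt} the mass of $\nu_t$ is constant, and we normalize it to be $1$.

\begin{prop}\label{fisher}
If $|\Tor|\le\delta$ on $N\times[0,t_0]$, then for $0<s<t_0$,
$$\int_N|\nabla f|\,d\nu_s\le C(n)\big(\delta+s^{-1/2}+(t_0-s)^{-1/2}\big).$$
\end{prop}

\begin{proof}
In this proof $c$ and $C$ are positive constants depending only on $n$. Fix $s$, work on $[s,t_0]$, and put
\begin{gather*}
\mu=\delta^2+n/s,\qquad W=\mu+|\nabla f|^2,\qquad P=R+2\mu,\\
Z=|\Ric|^{7/4}+P^{7/4}+P^{-5/4}|\nabla P|^2 .
\end{gather*}
Then $|\Tor|\le\mu^{1/2}$, and $P\ge\mu$ by \eqref{R-low}. We differentiate the integrals of $P^{3/4}$ and $W^{3/4}$. The first step needs an exponent below $1$, and the second an exponent above $1/2$.

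\emph{Step 1.} By \eqref{scalar} and \eqref{compare}, $(\p_t-L)P=|\Ric|^2+\Tor*\nabla P$. Hence
\begin{align*}
(\p_t-L)P^{3/4}&=\tfrac34P^{-1/4}\big(|\Ric|^2+\Tor*\nabla P\big)+\tfrac3{16}P^{-5/4}|\nabla P|^2\\
&\ge\tfrac34P^{-1/4}|\Ric|^2+\tfrac18P^{-5/4}|\nabla P|^2-C\mu P^{3/4}.
\end{align*}
From $P^2\le2n|\Ric|^2+8\mu^2$ we get $P^{7/4}\le2nP^{-1/4}|\Ric|^2+8\mu^{7/4}$. Separating the cases $|\Ric|\ge P$ and $|\Ric|<P$ gives $|\Ric|^{7/4}\le P^{-1/4}|\Ric|^2+P^{7/4}$. Applying Young's inequality to $\mu P^{3/4}$, we obtain from \eqref{ddt}
\begin{equation}\label{step1}
\frac d{dt}\int P^{3/4}d\nu\ge c\int Z\,d\nu-C\mu^{7/4}.
\end{equation}

\emph{Step 2.} Let
$$X=\int W^{-1/4}|D^2f|^2d\nu,\qquad Y=\int W^{7/4}d\nu .$$
Since $\nabla u=u\nabla f$,
\begin{align*}
\int W^{3/4}|\nabla f|^2d\nu&=-\int\operatorname{div}(W^{3/4}\nabla f)\,d\nu\\
&\le C\int W^{3/4}|D^2f|\,d\nu\le CX^{1/2}Y^{1/2}.
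\end{align*}
Thus $Y\le\mu Y^{3/7}+CX^{1/2}Y^{1/2}$, which gives
\begin{equation}\label{YX}
Y\le C(X+\mu^{7/4}).
\end{equation}

Write $\mathcal D=\p_t+L+2\la\nabla f,\nabla\,\cdot\,\ra$. We have $\p_tf=-Lf-|\nabla f|^2+R$. The Bochner formula, \eqref{flow} and \eqref{compare} give
$$\mathcal DW=2|D^2f|^2+2\la\nabla P,\nabla f\ra+(\Ric+\nabla\Tor+\Tor*\Tor)*\nabla f*\nabla f .$$
Since $|\nabla W|^2\le4W|D^2f|^2$,
\begin{align*}
\mathcal DW^{3/4}&=\tfrac34W^{-1/4}\mathcal DW-\tfrac3{16}W^{-5/4}|\nabla W|^2\\
&\ge\tfrac34W^{-1/4}|D^2f|^2+\nabla\Tor*E\\
&\quad-C\big(W^{1/4}|\nabla P|+W^{3/4}|\Ric|+\mu W^{3/4}\big),
\end{align*}
where $E=W^{-1/4}\nabla f\otimes\nabla f$. Now $|E|\le CW^{3/4}$ and $|DE|\le CW^{1/4}|D^2f|$. So \eqref{ddt} and \eqref{ibp} yield
\begin{multline*}
\frac d{dt}\int W^{3/4}d\nu\ge\tfrac34X-C\int\Big(\mu^{1/2}W^{1/4}|D^2f|+\mu^{1/2}W^{5/4}\\
+\mu W^{3/4}+W^{3/4}|\Ric|+W^{1/4}|\nabla P|\Big)d\nu .
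\end{multline*}
By Young's inequality and $\mu\le P$, for any $\theta>0$ each of the five terms in the integrand is at most
$$\theta\big(W^{-1/4}|D^2f|^2+W^{7/4}\big)+C_\theta Z.$$
For the last term, use $W^{1/4}|\nabla P|\le P^{-5/4}|\nabla P|^2+P^{5/4}W^{1/2}$ and then the exponents $7/5$ and $7/2$. Taking $\theta=\theta(n)$ small and using \eqref{YX}, we get
\begin{equation}\label{step2}
\frac d{dt}\int W^{3/4}d\nu\ge cY-C\int Z\,d\nu .
\end{equation}

\emph{Step 3.} Let $G=\int(W^{3/4}+AP^{3/4})\,d\nu$ with $A=A(n)$ large. By \eqref{step1}, \eqref{step2} and Jensen's inequality,
$$G'\ge c\int(W^{7/4}+P^{7/4})\,d\nu-C\mu^{7/4}\ge c_1G^{7/3}-C_1\mu^{7/4}$$
on $[s,t_0]$. If $c_1G^{7/3}\ge2C_1\mu^{7/4}$ at time $s$, then this inequality persists, and $(G^{-4/3})'\le-\frac23c_1$ on $[s,t_0]$. This forces $G(s)^{-4/3}\ge\frac23c_1(t_0-s)$. In either case
$$G(s)\le C\big(\mu+(t_0-s)^{-1}\big)^{3/4}.$$
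Finally $\int|\nabla f|\,d\nu_s\le G(s)^{2/3}$ by H\"older's inequality.
\end{proof}

We next prove the integrated Schwarz lemma.

\begin{lma}\label{int-schwarz}
Let $S=\tr_g\tilde h$. If $|\Tor|+|\nabla F|\le\delta$ on $N\times[0,t_0]$, then
$$\frac d{dt}\int S\,d\nu\le\int\Big(KS^2+C(n)S\big(\delta^2+\delta|\nabla f|\big)\Big)d\nu .$$
\end{lma}

\begin{proof}
Let $\tilde\Gamma$ and $\tilde R$ be the Chern connection and curvature of $\tilde h$, and put
$$\Psi=\tilde\Gamma-\Gamma,\qquad \Phi=\tilde h_{m\bar l}\,g^{i\bar j}g^{p\bar q}\Psi^m_{pi}\overline{\Psi^l_{qj}}.$$
Then $\nabla_p\tilde h_{i\bar j}=\Psi_{pi}^m\tilde h_{m\bar j}$ and $\nabla_{\bar q}\Psi^m_{pi}=R_{p\bar qi}{}^m-\tilde R_{p\bar qi}{}^m$. As in \cite[Lemma 3.1]{HLTT}, these identities give
$$\heat S=-\Phi+g^{i\bar j}g^{p\bar q}\tilde R_{p\bar qi\bar j}+g^{i\bar j}\tilde h_{m\bar j}\big(R_i{}^m-g^{p\bar q}R_{p\bar qi}{}^m\big).$$
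By \eqref{bianchi} the last term is $\nabla\Tor*\tilde h$. We have $\tilde R_{p\bar qi\bar j}=e^{2F}R^h_{p\bar qi\bar j}-2F_{p\bar q}\tilde h_{i\bar j}$. So by \eqref{royden} and $F\ge0$, the middle term is at most $KS^2-2S\Delta F$. Using \eqref{compare} and $|\nabla S|\le C|\nabla\tilde h|$, we obtain
$$(\p_t-L)S\le-\Phi+KS^2-2S\,LF+\nabla\Tor*\tilde h+C\delta|\nabla\tilde h|+C\delta^2S .$$
Integrate against $\nu$. We have
$$-\int S\,LF\,d\nu=\int\la\nabla F,\nabla S+S\nabla f\ra\,d\nu ,$$
and we apply \eqref{ibp} with $E=\tilde h$, noting that $|\tilde h|\le CS$. The result is
$$\frac d{dt}\int S\,d\nu\le\int\Big(-\Phi+C\delta|\nabla\tilde h|+KS^2+CS\big(\delta^2+\delta|\nabla f|\big)\Big)d\nu .$$
Since $\tilde h\le Sg$, we have $|\nabla\tilde h|^2\le CS\Phi$. So the first two terms sum to at most $C\delta^2S$.
\end{proof}

Together these estimates give an existence time which does not depend on any second derivative of $\psi$.

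\begin{prop}\label{approx-exist}
Let $T>0$ and $n'>n$ satisfy $n'KT<1$. There is $\e_0=\e_0(n,n',K,T)>0$ such that, if $\e\le\e_0$, the regular solution with $g(0)=\tilde g_0$ exists on $N\times[0,T]$ and satisfies
$$\tr_{g(t)}\tilde h\le y(t):=\frac{n'}{1-n'Kt}.$$
\end{prop}

\begin{proof}
Here $C$ depends only on $n,n',K$ and $T$. By \eqref{data}, $S\le n$ at $t=0$. Suppose that the regular solution exists and satisfies $S\le y$ on $[0,t_0]$, where $0<t_0\le T$. Since the flow preserves $d\omega$, \eqref{data} gives
$$\Tor_{ij\bar l}=2(F_i\tilde h_{j\bar l}-F_j\tilde h_{i\bar l}),\qquad|\nabla F|^2\le S\e^2 .$$
So $|\Tor|+|\nabla F|\le C\e$ on $N\times[0,t_0]$. The function $s^{-1/2}+(t_0-s)^{-1/2}$ has integral $4\sqrt{t_0}$ over $(0,t_0)$, and $y'=Ky^2$. Lemma \ref{int-schwarz} and Proposition \ref{fisher} therefore give
$$\int S\,d\nu_{t_0}\le n+\int_0^{t_0}Ky^2\,dt+C\e=y(t_0)-(n'-n)+C\e .$$
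The constant does not depend on $w_0$. We may choose $w_0$ so that $\nu_{t_0}$ concentrates at any given point. As $S$ is bounded and continuous, it follows that
$$\sup_NS(t_0)\le y(t_0)-\tfrac12(n'-n)$$
when $\e_0$ is small. Along a regular solution $\sup_NS(t)$ is continuous in $t$. Hence $S\le y$ holds on the whole interval of existence within $[0,T]$, and this bound allows the solution to be continued up to time $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Choose $T_j\uparrow\frac1{nK}$ and $n_j\downarrow n$ with $n_jKT_j<1$, and fix $p\in M$. Since $h$ is complete, smoothing a truncation of the distance from $p$ gives $\psi_j\in C_c^\infty(M)$ with
$$0\le\psi_j\le1,\qquad\psi_j=1\text{ on }B_h(p,j),\qquad|\nabla\psi_j|_h\le\e_0(n,n_j,K,T_j).$$
Let $g_j(t)$, $t\in[0,T_j]$, be the solution given by Proposition \ref{approx-exist} on the component of $\{\psi_j>0\}$ containing $p$. On $B_h(p,j)$ it is a \KR flow with $g_j(0)=g_0$ and $\tr_{g_j(t)}h\le n_j/(1-n_jKt)$. By Lemma \ref{local}, a subsequence converges in $C^\infty_{loc}(M\times[0,\frac1{nK}))$. The limit is a \KR flow from $g_0$ with the stated trace bound, which implies that it is complete.
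\end{proof}

\section{uniqueness of instantaneously complete flows}

For a \KR flow $\omega(t)$ starting from $\omega_0$, let $\phi=\int_0^t\log(\omega(\tau)^n/\omega_0^n)\,d\tau$ be its potential. Then
\begin{equation}\label{potential}
\omega(t)=\omega_0-t\Ric(\omega_0)+\ddb\phi,\qquad\ddot\phi=-R .
\end{equation}
We show that an instantaneously complete flow has the largest potential.

\begin{prop}\label{maximal}
Let $g(t)$ and $\hat g(t)$ be \KR flows on $M\times[0,T]$ with the same initial metric, and with potentials $\phi$ and $\hat\phi$. If $\hat g$ is instantaneously complete, then $\phi\le\hat\phi$.
\end{prop}

\begin{proof}
We compare $\phi$ with the tangent lines of $\hat\phi$ in time. For $s,t\in[0,T]$ put
$$V(x,s,t)=\phi(x,t)-\hat\phi(x,s)-(t-s)\,\p_s\hat\phi(x,s).$$
Let $\hat\Delta$ and $\hat R$ refer to $\hat g(s)$. By \eqref{potential},
$$\ddb V=\omega(t)-\hat\omega(s)+(t-s)\Ric(\hat\omega(s)),\qquad\p_sV=(t-s)\hat R,$$
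and $\p_tV=\log(\omega(t)^n/\hat\omega(s)^n)$. The scalar curvature cancels in $(\p_s-\hat\Delta)V$, and the arithmetic-geometric mean inequality gives
\begin{equation}\label{V-eq}
(\p_s-\hat\Delta)V=n-\tr_{\hat g(s)}g(t)\le n-ne^{\p_tV/n}.
\end{equation}
By Lemma \ref{instant}, $\p_sV(x,s,0)=-s\hat R\le n$. Since $V(x,0,0)=0$, we get
\begin{equation}\label{V-init}
V(x,s,0)\le ns .
\end{equation}

Fix $p\in M$, $\sigma\in(0,T)$ and $\beta>0$. Let $\eta(x,s)$ be the cutoff of Lemma \ref{cutoff} for $\hat g$ on $[\sigma,T]$, with $\theta<\beta/(4T)$. On the set where $\eta>0$, $\sigma<s\le T$ and $0<t\le T$, define
$$B(x,s,t)=ns-nt+nt\log\frac{(1+\beta)\,t}{(s-\sigma)\,\eta^2}.$$
We claim that $V\le B$. Suppose instead that $\sup(V-B)>0$. Since $\eta$ has compact support, there is a convergent maximizing sequence. We have $B\ge ns-nt+nt\log(t/T)$, so by \eqref{V-init} the limit has $t>0$. Then $B\to\infty$ if $\eta\to0$ or $s\to\sigma$. Hence the supremum is attained at a point with $t>0$, $s>\sigma$ and $\eta>0$. At that point
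$$\p_tV\ge\p_tB=n\log\frac{(1+\beta)\,t}{(s-\sigma)\,\eta^2}.$$
Moreover $(\p_s-\hat\Delta)\log\eta\le2\theta\eta^{-2}$, so
$$(\p_s-\hat\Delta)V\ge(\p_s-\hat\Delta)B\ge n-\frac{nt}{s-\sigma}-\frac{4nt\theta}{\eta^2}.$$
Substituting both inequalities in \eqref{V-eq} gives
$$1+\beta\le\eta^2+4\theta(s-\sigma)\le1+4\theta T,$$
a contradiction. This proves the claim.

Taking $x=p$ and $s=t>\sigma$, we find
$$\phi(p,t)-\hat\phi(p,t)\le nt\log\frac{(1+\beta)\,t}{t-\sigma}.$$
Now let $\sigma,\beta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Proposition \ref{maximal} applies in both directions, so the two potentials agree. By \eqref{potential}, so do the flows.
\end{proof}

\section{Proof of main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c=\frac{(n+1)\kappa}{2n}$. For $0<\e<1$, the metric $\e h$ is complete with $H_{\e h}\le0$. Theorem \ref{exist}, with reference metric $\e h$ and $K=0$, gives a complete \KR flow $g_\e(t)$ on $M\times[0,\infty)$ with $g_\e(0)=g_0+\e h$. By Lemma \ref{instant},
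$$\tr_{g_\e(t)}h\le\frac1{ct}.$$
We use this bound for $t\ge1$, and Lemma \ref{initial} in coordinate balls for $t\le1$. It follows that on each compact set $\tr_{g_\e(t)}h$ is bounded independently of $\e$ and $t$. By Lemma \ref{local}, there is a sequence $\e_i\to0$ along which $g_{\e_i}$ converges in $C^\infty_{loc}(M\times[0,\infty))$ to a \KR flow $g(t)$ with $g(0)=g_0$. The limit satisfies \eqref{main-est}. Hence $g(t)\ge cth$, and the flow is instantaneously complete. It is unique by Theorem \ref{unique}.

The convergence is as in \cite[Theorem 5.1]{HLTT}, and we include a short proof. Let $\bar g(t)=t^{-1}g(t)\ge ch$. By \eqref{scalar} and Lemma \ref{instant},
$$\p_t\log\det\bar g=-R-n/t\le0 .$$
So on each compact set, $\bar g(t)$ is uniformly equivalent to $h$ for $t\ge1$. By \cite{SW1}, a \KR flow which is uniformly equivalent to a fixed \K metric on a parabolic cylinder satisfies interior derivative estimates of all orders, independent of its initial data. Applying this to $\lambda^{-1}g(\lambda t)$, $t\in[1,2]$, for $\lambda\ge1$, we see that all derivatives of $\bar g(t)$ are locally bounded as $t\to\infty$. The decreasing volume forms $\bar\omega(t)^n$ therefore converge in $C^\infty_{loc}$ to a smooth positive volume form $\Omega$, and $\Ric(\omega(t))\to\Ric(\Omega)$. Hence
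$$\bar\omega(t)=\frac{\omega_0}t-\frac1t\int_0^t\Ric(\omega(\tau))\,d\tau\longrightarrow\omega_{KE}:=-\Ric(\Omega)$$
in $C^\infty_{loc}$. Then $\omega_{KE}^n=\Omega$, so $\Ric(\omega_{KE})=-\omega_{KE}$. Also $\tr_{g_{KE}}h\le1/c$, so $g_{KE}$ is complete.

By Yau's Schwarz lemma for volume forms \cite{Yau,ChengYau}, two complete \K metrics with $\Ric(\omega)=-\omega$ have the same volume form, and hence are equal. Thus $g_{KE}$ does not depend on $g_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main-cor}]
Apply Theorem \ref{main} with $g_0=h$. The estimate and the uniqueness were established in the last two paragraphs of its proof.
\end{proof}

\begin{rem}
Neither hypothesis on $h$ in Corollary \ref{main-cor} can be omitted. The metric $(1+|z|^2)|dz|^2$ on $\mathbb C$ is complete with $H<0$, but $\mathbb C$ has no complete metric of constant negative curvature. For $n\ge2$ the punctured ball has an incomplete metric with constant $H<0$. It is not pseudoconvex, so it has no complete negative \KE metric by \cite{MokYau}.
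\end{rem}

\begin{rem}
The round sphere shows that the existence time in Theorem \ref{exist} is optimal for $n=1$. We do not claim that it is optimal for $n\ge2$. We also make no claim that $g(t)$ or $g_{KE}$ has bounded curvature.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ChauLee} Chau, A.; Lee, M.-C., {\sl The K\"ahler Ricci flow around complete bounded curvature K\"ahler metrics}, Trans. Amer. Math. Soc. 373 (2020); arXiv:1904.02233.

\bibitem{Chen} Chen, B.-L., {\sl Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009), 363--382.

\bibitem{ChengYau} Cheng, S.-Y.; Yau, S.-T., {\sl On the existence of a complete K\"ahler metric on noncompact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. 33 (1980), 507--544.

\bibitem{GT} Giesen, G.; Topping, P. M., {\sl Existence of Ricci flows of incomplete surfaces}, Comm. Partial Differential Equations 36 (2011), 1860--1880.

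\bibitem{Hochard} Hochard, R., {\sl Short-time existence of the Ricci flow on complete, non-collapsed 3-manifolds with Ricci curvature bounded from below}, arXiv:1603.08726.

\bibitem{HLT} Huang, S.; Lee, M.-C.; Tam, L.-F., {\sl Instantaneously complete Chern-Ricci flow and K\"ahler-Einstein metrics}, Calc. Var. Partial Differential Equations 58 (2019), no. 161.

\bibitem{HLTT} Huang, S.; Lee, M.-C.; Tam, L.-F.; Tong, F., {\sl Longtime existence of K\"ahler Ricci flow and holomorphic sectional curvature}, Comm. Anal. Geom. 30 (2022); numbering as in arXiv:1805.12328.

\bibitem{HP1} Huang, S.; Peng, Z., {\sl Strong uniqueness for instantaneously complete Chern-Ricci flow}, arXiv:2610.08233.

\bibitem{HP2} Huang, S.; Peng, Z., {\sl Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.

\bibitem{Lee} Lee, M.-C., {\sl Complete K\"ahler-Einstein metric on Stein manifolds with negative curvature}, Int. Math. Res. Not. IMRN (2022); numbering as in the arXiv version of October 2019.

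\bibitem{LeeTam} Lee, M.-C.; Tam, L.-F., {\sl Chern-Ricci flows on noncompact complex manifolds}, J. Differential Geom. 115 (2020); arXiv:1708.00141.

\bibitem{MokYau} Mok, N.; Yau, S.-T., {\sl Completeness of the K\"ahler-Einstein metric on bounded domains and the characterization of domains of holomorphy by curvature conditions}, Proc. Sympos. Pure Math. 39, Part 1 (1983), 41--59.

\bibitem{Nomura} Nomura, R., {\sl K\"ahler manifolds with negative holomorphic sectional curvature, K\"ahler-Ricci flow approach}, Int. Math. Res. Not. IMRN (2018).

\bibitem{Perelman} Perelman, G., {\sl The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Royden} Royden, H. L., {\sl The Ahlfors-Schwarz lemma in several complex variables}, Comment. Math. Helv. 55 (1980), 547--558.

\bibitem{SW1} Sherman, M.; Weinkove, B., {\sl Interior derivative estimates for the K\"ahler-Ricci flow}, Pacific J. Math. 257 (2012), 491--501.

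\bibitem{SW2} Sherman, M.; Weinkove, B., {\sl Local Calabi and curvature estimates for the Chern-Ricci flow}, New York J. Math. 19 (2013), 565--582.

\bibitem{Shi} Shi, W.-X., {\sl Ricci flow and the uniformization on complete noncompact K\"ahler manifolds}, J. Differential Geom. 45 (1997), 94--220.

\bibitem{Tong} Tong, F., {\sl The K\"ahler-Ricci flow on manifolds with negative holomorphic curvature}, arXiv:1805.03562.

\bibitem{Topping} Topping, P. M., {\sl Uniqueness of instantaneously complete Ricci flows}, Geom. Topol. 19 (2015), 1477--1492.

\bibitem{TW} Tosatti, V.; Weinkove, B., {\sl On the evolution of a Hermitian metric by its Chern-Ricci form}, J. Differential Geom. 99 (2015), 125--163.

\bibitem{TosattiYang2017} Tosatti, V.; Yang, X., {\sl An extension of a theorem of Wu-Yau}, J. Differential Geom. 107 (2017), 573--579.

\bibitem{WuYau2016} Wu, D.; Yau, S.-T., {\sl Negative holomorphic curvature and positive canonical bundle}, Invent. Math. 204 (2016), 595--604.

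\bibitem{WuYau2020} Wu, D.; Yau, S.-T., {\sl Invariant metrics on negatively pinched complete K\"ahler manifolds}, J. Amer. Math. Soc. 33 (2020), 103--133.

\bibitem{Yau} Yau, S.-T., {\sl A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. 100 (1978), 197--203.

\end{thebibliography}
\end{document}
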